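\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dom}{dom}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{example}{Example}

\title{On the Non-Expansiveness of the Wasserstein Proximity Operator With a Weakly Convex Penalty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the proximity operator of a penalty on probability measures, with the 2-Wasserstein distance in place of the Euclidean distance. This operator is one step of the Jordan--Kinderlehrer--Otto (JKO) scheme. It is a long-standing question whether the operator is non-expansive when the penalty is convex along generalized geodesics. The main instances are the entropy and the projection onto measures with density at most one. We answer the question affirmatively in every dimension. More generally, for a $\rho$-weakly convex penalty and a step-size $\alpha$ with $\alpha\rho<1$, the operator is Lipschitz with the optimal constant $1/(1-\alpha\rho)$. After a rescaling, it also satisfies a form of firm non-expansiveness.
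\end{abstract}

\section{Introduction}

Let $\Ps$ be the set of probability measures on $\R^n$ with finite second moment, equipped with the 2-Wasserstein distance $W$. Many algorithms for diffusion equations, congested motion and sampling repeatedly apply the operator
\begin{equation}\label{eqn:T}
T_\alpha(\mu)=\arg\min_{\eta\in\Ps}\;\frac{1}{2\alpha}\,W^2(\eta,\mu)+P(\eta),
\end{equation}
where $\alpha>0$ is a step-size and $P:\Ps\to(-\infty,\infty]$ is a penalty. If $P$ is the entropy, \eqref{eqn:T} is the JKO step for the heat equation \cite{JKO}. If $P$ is the indicator function of the measures with density at most one, \eqref{eqn:T} is the projection that arises in models of crowd motion \cite{MRS}. All penalties in this paper are proper and lower semi-continuous with respect to $W$.

The Euclidean counterpart of $T_\alpha$ is well understood, even when the penalty is not convex. By moving a quadratic from the distance term into the penalty, Bayram obtained the following.

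\begin{prop}\cite{Bayram}\label{prop:Euclid}
Let $P:\R^n\to\R$ be such that $P(x)+\frac{\rho}{2}|x|^2$ is convex, and let $\alpha\rho<1$. Then the proximity operator $T_\alpha$ of $P$ is $(1-\alpha\rho)^{-1}$-Lipschitz, and $x\mapsto T_\alpha\bigl((1-\alpha\rho)x\bigr)$ is firmly non-expansive. \qed
\end{prop}

To ask the same question in $\Ps$, we need the notion of convexity introduced in \cite[Sec.~9.2]{AGS}. For square integrable random vectors, write $\langle X,Y\rangle=\E[X\cdot Y]$ and $\|X\|^2=\langle X,X\rangle$. We call a pair $(X,Y)$ \emph{optimal} if $\|X-Y\|=W(\law X,\law Y)$.

\begin{defn}\label{defn:wc}
Let $\rho\in\R$. A penalty $P$ is \emph{$\rho$-weakly convex} (along generalized geodesics) if the following holds for every base $\mu\in\Ps$ and all $\eta_0,\eta_1\in\dom P$. There is a triple $(X_0,X_1,Y)$ with marginals $\eta_0,\eta_1,\mu$ such that $(X_0,Y)$ and $(X_1,Y)$ are optimal and, with $X_s=(1-s)X_0+sX_1$,
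\begin{equation}\label{eqn:wc}
P(\law X_s)\le(1-s)P(\eta_0)+sP(\eta_1)+\frac{\rho}{2}\,s(1-s)\,\|X_0-X_1\|^2,\qquad 0\le s\le1.
\end{equation}
If $\rho=0$, we simply call $P$ \emph{convex}. \qed
\end{defn}

Negative values of $\rho$ are allowed and correspond to strong convexity. For convex $P$, the gradient flow approximated by the iterates of \eqref{eqn:T} is non-expansive \cite{AGS}. For $T_\alpha$ itself, the usual argument gives only H\"older continuity with exponent $1/2$ on bounded sets. The obstacle is that $\Ps$ is positively curved when $n\ge2$, and in positive curvature a projection onto a geodesically convex set can even be discontinuous (see Example~\ref{ex:geo}). Whether $T_\alpha$ is nevertheless non-expansive is a question discussed in \cite{CC} for general convex penalties, and in \cite{DMSV,Santambrogio,AM} for the density constraint. Our main result answers it.

\begin{prop}\label{prop:main}
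Let $P$ be $\rho$-weakly convex and let $\alpha\rho<1$. Then $T_\alpha$ is single-valued on $\Ps$, and
\begin{equation}\label{eqn:main}
W\bigl(T_\alpha(\mu),T_\alpha(\nu)\bigr)\le\frac{1}{1-\alpha\rho}\,W(\mu,\nu)\qquad\text{for all }\mu,\nu\in\Ps .
\end{equation}
In particular, $T_\alpha$ is non-expansive for every $\alpha>0$ if $P$ is convex. \qed
\end{prop}

The constant cannot be lowered, and no regularity is required of $\mu$, $\nu$ or $P$. We will derive \eqref{eqn:main} from a stronger inequality. For $a>0$, let $a\cdot\mu$ be the image of $\mu$ under $x\mapsto ax$.

\begin{prop}\label{prop:firm}
Under the hypotheses of Prop.~\ref{prop:main}, let $S_\alpha(\mu)=T_\alpha\bigl((1-\alpha\rho)\cdot\mu\bigr)$. Then, for all $\mu,\nu\in\Ps$,
\begin{equation}\label{eqn:firm}
W^2\bigl(S_\alpha(\mu),S_\alpha(\nu)\bigr)+\Bigl(W\bigl(\mu,S_\alpha(\mu)\bigr)-W\bigl(\nu,S_\alpha(\nu)\bigr)\Bigr)^2\le W^2(\mu,\nu).
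\end{equation}
\qed
\end{prop}

This is the inequality that defines firm non-expansiveness, with the two residuals replaced by their lengths. For the penalties mentioned at the outset, Prop.~\ref{prop:main} reads as follows.

\begin{prop}\label{prop:cases}
\begin{enumerate}[(i)]
\item Let $\Omega\subset\R^n$ be closed and convex with volume at least one. The $W$-projection onto
\[
K=\{\eta\in\Ps:\ \eta=u\,dx,\ u\le 1,\ \eta(\Omega)=1\}
\]
is non-expansive on $\Ps$.
\item Let $P(\eta)=\int\Theta(u)\,dx+\int g\,d\eta$ if $\eta=u\,dx$, and $P(\eta)=\infty$ otherwise. Here $\Theta(u)=u\log u$, or $\Theta(u)=u^\gamma/(\gamma-1)$ with $\gamma>1$, and $g:\R^n\to\R$ is such that $g(x)-\frac\lambda2|x|^2$ is convex. If $1+\alpha\lambda>0$, then $T_\alpha$ is $(1+\alpha\lambda)^{-1}$-Lipschitz. \qed
\end{enumerate}
\end{prop}

\subsection*{Adding a Data Fidelity Term}

Consider now the cost $D(\mu)=\int f\,d\mu+P(\mu)$. The counterpart in $\Ps$ of the iterative shrinkage/thresholding algorithm (ISTA) is the proximal gradient method of \cite{SKL},
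\begin{equation}\label{eqn:ISTA}
\mu^{k+1}=A(\mu^k),\qquad A(\mu)=T_\alpha\bigl((I-\alpha\nabla f)_\#\,\mu\bigr),
\end{equation}
where $\#$ denotes the push-forward. In practice \eqref{eqn:T} is solved only approximately, so it is important to know how errors propagate.

\begin{prop}\label{prop:ISTA}
Let $0\le\rho\le\sigma_m\le\sigma_M$ with $\sigma_M>0$. Let $P$ be $\rho$-weakly convex and $\alpha\rho<1$. Let $f:\R^n\to\R$ be such that $f(x)-\frac{\sigma_m}{2}|x|^2$ and $\frac{\sigma_M}{2}|x|^2-f(x)$ are convex. Set
\[
q=\frac{\max\bigl(|1-\alpha\sigma_m|,\,|1-\alpha\sigma_M|\bigr)}{1-\alpha\rho}.
\]
\begin{enumerate}[(i)]
\item $A$ is $q$-Lipschitz, and $q\le1$ whenever $\alpha\le2/(\sigma_M+\rho)$.
\item If $W\bigl(\tilde\mu^{k+1},A(\tilde\mu^k)\bigr)\le\delta_k$ for all $k$, then $W(\tilde\mu^k,\mu^k)\le q^k\,W(\tilde\mu^0,\mu^0)+\sum_{j<k}q^{k-1-j}\delta_j$.
\item If $\alpha\le1/\sigma_M$ and $\mu^*$ minimizes $D$, then $A(\mu^*)=\mu^*$ and $W(\mu^k,\mu^*)\le q^k\,W(\mu^0,\mu^*)$. \qed
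\end{enumerate}
\end{prop}

\subsection*{Related Work and Contribution}

Proximity operators of convex functions are non-expansive in spaces of non-positive curvature \cite{Mayer}. This covers $n=1$, where $\Ps$ is isometric to a convex subset of a Hilbert space. For $n\ge2$, Carlen and Craig \cite{CC} proved a contraction inequality for a modified quantity, obtained by adding squared slopes of $P$ to $W^2$. Craig \cite{Craig} used an approximate contraction inequality to prove the exponential formula. The inequality \eqref{eqn:main} is available for penalties that are convex along \emph{all} couplings, because these lift to convex functions on a Hilbert space \cite{CSS}. That class contains neither the entropy nor the indicator of $K$: if $X$ has a symmetric density, the midpoint of $X$ and $-X$ has no density.

For the projection onto $K$, H\"older continuity with exponent $1/2$ is due to Roudneff-Chupin \cite{RC}; see also \cite{DMSV}. Adve and M\'esz\'aros \cite{AM} proved non-expansiveness for $n=1$ and in some special cases for $n\geq 2$, and showed that it fails for certain $p$-Wasserstein distances with $p\ne2$. A contraction principle for JKO steps in the $L^1$ norm is given in \cite{JKT}. Inexact versions of \eqref{eqn:T} and \eqref{eqn:ISTA} are analyzed in \cite{DFN} without using non-expansiveness, and particle versions of the JKO scheme in \cite{DGW}. We do not know of an earlier proof of \eqref{eqn:main} for $n\ge2$ that covers either the entropy or the set $K$.

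Definition~\ref{defn:wc} is suited to comparing two minimizers that share a base. The difficulty in \eqref{eqn:main} is that the bases differ. Our contribution is a way to avoid that comparison. We keep the base fixed and tilt the penalty by $\varepsilon\int h\,d\eta$, where $h$ is an arbitrary smooth function. The tilted penalty is only weakly convex but, as in \cite{Bayram}, the distance term absorbs its concavity. We then compute the mixed variation of the minimum value, with respect to the tilt and the base, in both orders. One order gives the response of $\int h\,dT_\alpha(\mu)$ to a motion of $\mu$. The other gives the response of the optimal coupling to the tilt, which Definition~\ref{defn:wc} controls.

The remaining ingredients are borrowed. The rescaling that reduces $\rho\neq0$ to $\rho=0$ is that of \cite{Bayram}. The idea of proving contraction by following the image of a curve is used for continuous flows in \cite{OW}. The passage from test functions to $W$ through the Hamilton--Jacobi equation follows \cite{BGL,Kuwada}.

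\subsection*{Outline}

Section~\ref{sec:pre} collects the facts we need from optimal transport. Section~\ref{sec:scale} transfers the rescaling to $\Ps$ and shows that \eqref{eqn:T} is well-posed. Section~\ref{sec:proof} proves Prop.~\ref{prop:main} and Prop.~\ref{prop:firm}, and Section~\ref{sec:cons} proves Prop.~\ref{prop:cases} and Prop.~\ref{prop:ISTA}. The examples in Section~\ref{sec:ex} show that the results are sharp. Section~\ref{sec:conc} lists some remaining questions. Table~\ref{table:symb} summarizes the notation.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\centering
\caption{Notation\label{table:symb}}
\begin{tabular}{l}
\hline
$\Ps$, $W$ : measures with finite second moment, 2-Wasserstein distance\\
$P$, $\rho$ : penalty and its weak-convexity parameter (Defn.~\ref{defn:wc})\\
$T_\alpha$, $S_\alpha$ : proximity operator \eqref{eqn:T} and its rescaled version\\
$\|\cdot\|$, $\langle\cdot,\cdot\rangle$ : $L^2$ norm and inner product of random vectors\\
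$\Hs$ : bounded smooth functions on $\R^n$ with all derivatives bounded\\
\hline
\end{tabular}
\end{table}

\section{Definitions and Results from Optimal Transport}\label{sec:pre}

We use the following standard facts \cite{AGS,Villani}. The space $(\Ps,W)$ is complete, and optimal pairs exist for any two marginals. Two joint laws with a common marginal can be realized on one probability space so that they share the corresponding variable; this is called \emph{gluing}. Finally, if each marginal of a sequence of joint laws converges in $W$, then a subsequence of the joint laws converges in the Wasserstein distance of the product space.

The first lemma is a known form of Kantorovich duality \cite{BGL,Kuwada}.

\begin{lem}\label{lem:dual}
For $\eta_0,\eta_1\in\Ps$,
\[
\frac12W^2(\eta_0,\eta_1)\le\sup\Bigl\{\int h_1\,d\eta_1-\int h_0\,d\eta_0\Bigr\}.
\]
The supremum is over bounded smooth functions $h_t(x)$ on $[0,1]\times\R^n$, with all derivatives bounded, that satisfy
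\begin{equation}\label{eqn:HJ}
\partial_th_t+\tfrac12|\nabla h_t|^2\le0 .
\end{equation}
\begin{proof}
Let $Q_t\varphi(x)=\inf_y\{\varphi(y)+|x-y|^2/(2t)\}$ and $Q_0\varphi=\varphi$. By Kantorovich duality \cite{Villani}, $\frac12W^2(\eta_0,\eta_1)$ is the supremum of $\int Q_1\varphi\,d\eta_1-\int\varphi\,d\eta_0$ over bounded Lipschitz $\varphi$. For such $\varphi$, the function $Q_t\varphi(x)$ is bounded and Lipschitz on $[0,\infty)\times\R^n$, and it satisfies \eqref{eqn:HJ} with equality almost everywhere \cite[Sec.~3.3]{Evans}. Average $Q_{t+s}\varphi(x-y)$ against a smooth probability density supported in $\{0<s<\delta,\ |y|<\delta\}$. The result has bounded derivatives, satisfies \eqref{eqn:HJ} by Jensen's inequality, and tends to $Q_t\varphi(x)$ uniformly as $\delta\to0$.
\end{proof}
\end{lem}

The second lemma shows that it suffices to check Definition~\ref{defn:wc} for absolutely continuous bases, since these are dense in $\Ps$.

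\begin{lem}\label{lem:closed}
The set of bases $\mu$ for which the condition in Definition~\ref{defn:wc} holds is closed in $\Ps$.
\begin{proof}
Let $\mu_k\to\mu$, fix $\eta_0,\eta_1\in\dom P$, and take the corresponding triples $(X_0^k,X_1^k,Y^k)$. Along a subsequence, their joint laws converge in the Wasserstein distance to the law of some $(X_0,X_1,Y)$. The norms $\|X_i^k-Y^k\|$ and $\|X_0^k-X_1^k\|$ converge to those of the limit, so both limiting pairs $(X_i,Y)$ are optimal. Also $\law X_s^k\to\law X_s$ for each $s$. Thus \eqref{eqn:wc} passes to the limit by lower semi-continuity.
\end{proof}
\end{lem}

\section{Proximity Operators of Weakly Convex Penalties}\label{sec:scale}

Let $M(\eta)=\int|x|^2d\eta$. The rescaling of \cite{Bayram} remains valid in $\Ps$ because dilations preserve optimal pairs.

\begin{lem}\label{lem:scale}
Let $P$ be $\rho$-weakly convex and $c=1-\alpha\rho>0$. Then $P_\rho=P+\frac\rho2M$ is convex, and
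\begin{equation}\label{eqn:scale}
P(\eta)+\frac{1}{2\alpha}W^2(\eta,c\cdot\mu)=P_\rho(\eta)+\frac{c}{2\alpha}W^2(\eta,\mu)+\text{const.},
\end{equation}
where the constant does not depend on $\eta$. Hence $S_\alpha$ is the proximity operator of $P_\rho$ with step-size $\alpha/c$.
\begin{proof}
$M$ is continuous on $\Ps$, and $\|X_s\|^2=(1-s)\|X_0\|^2+s\|X_1\|^2-s(1-s)\|X_0-X_1\|^2$. Adding $\rho/2$ times this identity to \eqref{eqn:wc} shows that $P_\rho$ is convex.

Let $C(\eta,\mu)$ be the maximum of $\langle X,Y\rangle$ over pairs with marginals $\eta,\mu$. Then $W^2(\eta,\mu)=M(\eta)+M(\mu)-2C(\eta,\mu)$ and $C(\eta,c\cdot\mu)=c\,C(\eta,\mu)$. Up to constants, both sides of \eqref{eqn:scale} therefore equal $P(\eta)+\frac1{2\alpha}M(\eta)-\frac c\alpha C(\eta,\mu)$.
\end{proof}
\end{lem}

Suppose for the moment that $P$ is convex. Fix $\mu$ and let $F(\eta)=P(\eta)+W^2(\eta,\mu)/(2\alpha)$. Given $\eta_0,\eta_1\in\dom P$, take the triple of Definition~\ref{defn:wc}, put $\Delta=\|X_0-X_1\|$, and define
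\begin{equation}\label{eqn:G}
G(s)=(1-s)P(\eta_0)+sP(\eta_1)+\frac{\|X_s-Y\|^2}{2\alpha}
=(1-s)F(\eta_0)+sF(\eta_1)-\frac{s(1-s)}{2\alpha}\,\Delta^2 .
\end{equation}
Since $W(\law X_s,\mu)\le\|X_s-Y\|$, we have $F(\law X_s)\le G(s)$ on $[0,1]$, with equality at both ends. This gives the well-posedness of \eqref{eqn:T}, which is classical \cite[Ch.~4]{AGS}. We include the argument because we need it for arbitrary bases.

\begin{lem}\label{lem:exist}
If $P$ is $\rho$-weakly convex and $\alpha\rho<1$, then \eqref{eqn:T} has a unique solution for every $\mu\in\Ps$.
\begin{proof}
By Lemma~\ref{lem:scale}, we may take $\rho=0$. Fix $\eta_0\in\dom P$. By lower semi-continuity, $F\ge F(\eta_0)-1$ on a closed ball of some radius $r>0$ around $\eta_0$. If $\eta_1\in\dom P$ lies outside this ball, then $\Delta>r$, and $\law X_s$ lies in the ball for $s=r/\Delta$. From $G(s)\geq F(\eta_0)-1$ we get
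\[
F(\eta_1)-F(\eta_0)\ge-\frac\Delta r+\frac{\Delta(\Delta-r)}{2\alpha}.
\]
So $F$ is bounded from below. Taking $s=1/2$ in \eqref{eqn:G} now gives, for any $\eta_0,\eta_1\in\dom P$,
\[
W^2(\eta_0,\eta_1)\le4\alpha\bigl(F(\eta_0)+F(\eta_1)-2\inf F\bigr).
\]
Thus minimizing sequences are Cauchy, and their common limit is the only minimizer.
\end{proof}
\end{lem}

\section{Non-Expansiveness via Tilting (Proof of Prop.~\ref{prop:main} and Prop.~\ref{prop:firm})}\label{sec:proof}

Until Section~\ref{sec:end}, $P$ is convex and $\alpha>0$ is fixed. We write $T=T_\alpha$ and $R(\mu)=W\bigl(\mu,T(\mu)\bigr)$.

\subsection{Response of the Minimizer to a Tilt}

Fix $h\in\Hs$ and $b\in\R$, and let $L$ be a Lipschitz constant of $\nabla h$. For $\varepsilon>0$ with $\alpha\varepsilon|b|\le1/2$ and $2\alpha\varepsilon L<1$, consider the perturbed problem
\begin{equation}\label{eqn:tilt}
\min_{\eta\in\Ps}\;P(\eta)+\varepsilon\int h\,d\eta+\frac{1}{2\alpha_\varepsilon}W^2(\eta,\mu),
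\qquad\frac1{\alpha_\varepsilon}=\frac1\alpha+\varepsilon b .
\end{equation}
The parameter $b$ is needed only for the second term in \eqref{eqn:firm}. The tilted penalty $P+\varepsilon\int h$ is $\varepsilon L$-weakly convex, because $h(x)+\frac L2|x|^2$ is convex. Also $0<\alpha_\varepsilon\le2\alpha$, so $\alpha_\varepsilon\,\varepsilon L<1$. By Lemma~\ref{lem:exist}, \eqref{eqn:tilt} has a unique solution, which we call $T^\varepsilon(\mu)$.

\begin{lem}\label{lem:tilt}
For every $\mu\in\Ps$, there is a triple $(X,X^\varepsilon,Y)$ with marginals $T(\mu)$, $T^\varepsilon(\mu)$, $\mu$ such that $(X,Y)$ and $(X^\varepsilon,Y)$ are optimal and $U=(X-X^\varepsilon)/(\alpha\varepsilon)$ satisfies
\begin{subequations}
\begin{align}
\|U+b\,(Y-X^\varepsilon)\|^2&\le\|\nabla h(X^\varepsilon)\|^2+b^2\,\|Y-X^\varepsilon\|^2,\label{eqn:tilt1}\\
\|U\|&\le2\bigl(\sup|\nabla h|+|b|\,R(\mu)\bigr).\label{eqn:tilt2}
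\end{align}
\end{subequations}
\begin{proof}
Apply Definition~\ref{defn:wc} to $P$ with base $\mu$, $\eta_0=T(\mu)$ and $\eta_1=T^\varepsilon(\mu)$. Put $X=X_0$ and $X^\varepsilon=X_1$. Since $\eta_0$ minimizes $F$, the quadratic $G$ in \eqref{eqn:G} attains its minimum over $[0,1]$ at $s=0$. Hence $G'(0)\ge0$, and
\[
G'(1)=G'(0)+\Delta^2/\alpha\ge\Delta^2/\alpha .
\]
Next, consider
\[
G_\varepsilon(s)=G(s)+\varepsilon\,\E\,h(X_s)+\frac{\varepsilon b}{2}\,\|X_s-Y\|^2 .
\]
The total coefficient of $\|X_s-Y\|^2$ here is $1/(2\alpha_\varepsilon)>0$. So $G_\varepsilon(s)$ is an upper bound for the cost in \eqref{eqn:tilt} at $\law X_s$, with equality at $s=1$. Since $\eta_1$ minimizes that cost, $G_\varepsilon'(1)\le0$. Combining the two derivative bounds,
\[
\frac{\Delta^2}{\alpha}+\varepsilon\,\bigl\langle\nabla h(X^\varepsilon)+b\,(X^\varepsilon-Y),\,X^\varepsilon-X\bigr\rangle\le0 .
\]
With $H=\nabla h(X^\varepsilon)$ and $Z=Y-X^\varepsilon$, this is the same as
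\begin{equation}\label{eqn:mono}
\|U\|^2+b\,\langle Z,U\rangle\le\langle H,U\rangle .
\end{equation}
It follows that
\[
\|U+bZ\|^2\le2\langle H,U\rangle-\|U\|^2+b^2\|Z\|^2\le\|H\|^2+b^2\|Z\|^2,
\]
which is \eqref{eqn:tilt1}. From \eqref{eqn:mono} we also get $\|U\|\le\|H\|+|b|\,\|Z\|$. Since $\|Z\|\le R(\mu)+\alpha\varepsilon\|U\|$ and $\alpha\varepsilon|b|\le1/2$, we obtain \eqref{eqn:tilt2}.
\end{proof}
\end{lem}

\subsection{Response of the Minimum Value to the Base}

Fix $\mu_0,\mu_1\in\Ps$ and an optimal pair $(Y_0,Y_1)$ with these marginals. For $0\le t\le1$, set
\[
Y_t=(1-t)Y_0+tY_1,\qquad\mu_t=\law Y_t,\qquad w=\|Y_1-Y_0\|=W(\mu_0,\mu_1).
\]

\begin{lem}\label{lem:env}
Let $Q$ be a penalty and $a>0$. Suppose that
\[
e(t)=\min_\eta\Bigl\{Q(\eta)+\frac1{2a}W^2(\eta,\mu_t)\Bigr\}
\]
is attained for every $t\in[0,1]$. Then $e$ is Lipschitz on $[0,1]$. If $e$ is differentiable at $t\in(0,1)$, then
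\[
e'(t)=\frac1a\,\langle Y-X,V\rangle
\]
for \emph{every} triple $(X,Y,V)$ such that $\law X$ is a minimizer at $t$, $(X,Y)$ is optimal, and $(Y,V)$ has the law of $(Y_t,Y_1-Y_0)$.
\begin{proof}
Such triples exist for every $t\in[0,1]$, by gluing. The vector $Y+(t'-t)V$ has law $\mu_{t'}$. Using $\law X$ as a competitor at $t'$, we find
\begin{equation}\label{eqn:super}
e(t')\le Q(\law X)+\frac{\|Y+(t'-t)V-X\|^2}{2a}
=e(t)+\frac{t'-t}{a}\,\langle Y-X,V\rangle+\frac{(t'-t)^2}{2a}\,w^2 .
\end{equation}
Thus $e(t)-t^2w^2/(2a)$ has a supporting line from above at every point of $[0,1]$, including the endpoints. It is therefore concave and Lipschitz. At an interior point of differentiability, letting $t'$ tend to $t$ from both sides in \eqref{eqn:super} gives the formula.
\end{proof}
\end{lem}

Write $\eta_t=T(\mu_t)$ and $R_t=R(\mu_t)$. Let $e_0$ and $\bar e$ be the minimum values for $Q=P$ with $a=\alpha$ and $a=2\alpha$, respectively. Using $\eta_t$ as a competitor for $\bar e(t)$ gives $R_t^2\le4\alpha\bigl(e_0(t)-\bar e(t)\bigr)$. By Lemma~\ref{lem:env}, we conclude that
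\begin{equation}\label{eqn:Rbd}
\sup_{0\le t\le1}R_t<\infty .
\end{equation}

\subsection{Exchanging the Two Perturbations}

The next lemma is the central step of the proof.

\begin{lem}\label{lem:key}
For $h\in\Hs$ and $b\in\R$, let
\[
\ell(t)=\int h\,d\eta_t+\frac b2\,R_t^2,\qquad
N(t)=\Bigl(\int|\nabla h|^2\,d\eta_t+b^2R_t^2\Bigr)^{1/2}.
\]
Then $\ell$ is Lipschitz, $N$ is continuous, and
\begin{equation}\label{eqn:key}
|\ell(t')-\ell(t)|\le w\int_t^{t'}N(r)\,dr\qquad\text{for }0\le t\le t'\le1 .
\end{equation}
\begin{proof}
Let $e_\varepsilon(t)$ be the minimum value of \eqref{eqn:tilt} for $\mu=\mu_t$, and put
\[
\ell_\varepsilon(t)=\frac{e_\varepsilon(t)-e_0(t)}{\varepsilon}.
\]
By Lemma~\ref{lem:env}, $\ell_\varepsilon$ is Lipschitz. For a given $t$, let $(X,X^\varepsilon,Y)$ be the triple of Lemma~\ref{lem:tilt} for the base $\mu_t$. By \eqref{eqn:tilt2} and \eqref{eqn:Rbd},
\begin{equation}\label{eqn:close}
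\|X-X^\varepsilon\|\le C\varepsilon .
\end{equation}
Here and below, $C$ denotes constants independent of $t$ and $\varepsilon$.

We first let $\varepsilon\to0$ with $t$ fixed. Using each of the two minimizers as a competitor in the other problem gives
\[
\E\,h(X^\varepsilon)+\frac b2\,\|Y-X^\varepsilon\|^2\;\le\;\ell_\varepsilon(t)\;\le\;\E\,h(X)+\frac b2\,\|Y-X\|^2=\ell(t).
\]
In view of \eqref{eqn:close}, $\ell_\varepsilon(t)\to\ell(t)$ for every $t\in[0,1]$.

We now differentiate in $t$ with $\varepsilon$ fixed. For almost every $t$, both $e_\varepsilon$ and $e_0$ are differentiable. At such a $t$, glue a vector $V$ to $(X,X^\varepsilon,Y)$ so that $(Y,V)$ has the law of $(Y_t,Y_1-Y_0)$. Lemma~\ref{lem:env} applies to both $(X,Y,V)$ and $(X^\varepsilon,Y,V)$, with the same $V$. Therefore
\[
\ell_\varepsilon'(t)=\frac1\varepsilon\Bigl\langle\Bigl(\frac1\alpha+\varepsilon b\Bigr)(Y-X^\varepsilon)-\frac1\alpha\,(Y-X),\;V\Bigr\rangle
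=\bigl\langle U+b\,(Y-X^\varepsilon),\,V\bigr\rangle .
\]
By the Cauchy--Schwarz inequality, \eqref{eqn:tilt1} and \eqref{eqn:close},
\begin{equation}\label{eqn:deriv}
|\ell_\varepsilon'(t)|\le w\,\Bigl(\|\nabla h(X^\varepsilon)\|^2+b^2\|Y-X^\varepsilon\|^2\Bigr)^{1/2}\le w\,\bigl(N(t)+C\varepsilon\bigr).
\end{equation}
The function $N$ is bounded by \eqref{eqn:Rbd}. So the functions $\ell_\varepsilon$ are uniformly Lipschitz, and their limit $\ell$ is Lipschitz. Applying this conclusion to the pairs $(|\nabla h|^2,0)$ and $(0,1)$ in place of $(h,b)$ shows that $N$ is continuous. Integrating \eqref{eqn:deriv} and letting $\varepsilon\to0$ gives \eqref{eqn:key}.
\end{proof}
\end{lem}

\subsection{From Test Functions to the Distance}\label{sec:end}

\begin{proof}[Proof of Prop.~\ref{prop:firm}]
By Lemma~\ref{lem:scale}, it suffices to treat $\rho=0$, in which case $S_\alpha=T$. We use the notation above with $\mu_0=\mu$ and $\mu_1=\nu$. Let $h_t$ be as in Lemma~\ref{lem:dual}, let $\beta\in\R$ and $\delta>0$, and define
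\[
\psi(t)=\int h_t\,d\eta_t+\beta\,\sqrt{R_t^2+\delta}.
\]
By Lemma~\ref{lem:key}, $R_t^2$ is Lipschitz in $t$. By \eqref{eqn:key} with $b=0$,
\[
\Bigl|\int h_{t'}\,d\eta_{t'}-\int h_t\,d\eta_t\Bigr|\le\bigl(\sup|\partial_th|+w\sup|\nabla h|\bigr)\,|t'-t| .
\]
So $\psi$ is Lipschitz.

Fix $t\in(0,1)$ at which both $\psi$ and $R_t^2$ are differentiable. Define $\ell$ and $N$ as in Lemma~\ref{lem:key}, with the fixed choices $h=h_t$ and $b=\beta/\sqrt{R_t^2+\delta}$. Since $\partial_th_t\in\Hs$, the function $t'\mapsto\int\partial_th_t\,d\eta_{t'}$ is continuous. Hence, as $t'\downarrow t$,
\[
\psi(t')-\psi(t)=(t'-t)\int\partial_th_t\,d\eta_t+\ell(t')-\ell(t)+o(t'-t).
\]
Put $B=\int|\nabla h_t|^2d\eta_t$. Using \eqref{eqn:HJ}, \eqref{eqn:key}, the continuity of $N$ and the bound $b^2R_t^2\le\beta^2$, we get
\[
\psi'(t)\le-\frac B2+w\,\sqrt{B+\beta^2}\le\frac{w^2+\beta^2}{2}.
\]
This holds for almost every $t$. Integrate over $[0,1]$, let $\delta\to0$, and take the supremum over $h$. By Lemma~\ref{lem:dual},
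\[
\frac12\,W^2(\eta_0,\eta_1)+\beta\,(R_1-R_0)\le\frac{w^2+\beta^2}{2}.
\]
The choice $\beta=R_1-R_0$ gives \eqref{eqn:firm}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:main}]
$T_\alpha$ is single-valued by Lemma~\ref{lem:exist}. With $c=1-\alpha\rho$, we have $T_\alpha(\mu)=S_\alpha(c^{-1}\cdot\mu)$ and $W(c^{-1}\cdot\mu,c^{-1}\cdot\nu)=c^{-1}W(\mu,\nu)$. Dropping the second term in \eqref{eqn:firm} gives \eqref{eqn:main}.
\end{proof}

\begin{remark}
The proof of \eqref{eqn:main} invokes Definition~\ref{defn:wc} only for bases on one geodesic from $\mu$ to $\nu$, and for their dilations, which give the same condition. Some authors require \eqref{eqn:wc} only for bases in $\dom P$. Under that convention, \eqref{eqn:main} holds for all $\mu,\nu$ in the closure of $\dom P$. Indeed, Lemma~\ref{lem:closed} extends the condition to bases in the closure. Taking the base equal to $\eta_0$ shows that any two points of $\dom P$ are joined by a geodesic in $\dom P$, and the compactness argument of Lemma~\ref{lem:closed} carries this property over to the closure.
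\end{remark}

\section{Specific Penalties and ISTA (Proof of Prop.~\ref{prop:cases} and Prop.~\ref{prop:ISTA})}\label{sec:cons}

\begin{proof}[Proof of Prop.~\ref{prop:cases}]
Let $\Theta$ be one of the functions in (ii), or the indicator function of $[0,1]$. In each case $s\mapsto s^n\Theta(s^{-n})$ is convex and non-increasing. It is classical that $\int\Theta(u)\,dx$ is then lower semi-continuous on $\Ps$ and satisfies \eqref{eqn:wc} with $\rho=0$ for absolutely continuous bases; see \cite{McCann} and \cite[Sec.~9.3]{AGS}. By Lemma~\ref{lem:closed}, the same holds for all bases.

The constraint $\eta(\Omega)=1$ is closed and is preserved along any interpolation $X_s$. The term $\int g\,d\eta$ is lower semi-continuous and satisfies \eqref{eqn:wc} with $\rho=-\lambda$ along any interpolation $X_s$. So the indicator of $K$ is convex, and the penalty in (ii) is $(-\lambda)$-weakly convex. Both claims follow from Prop.~\ref{prop:main}.
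\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:ISTA}]
The map $I-\alpha\nabla f$ is Lipschitz on $\R^n$ with constant $\max(|1-\alpha\sigma_m|,|1-\alpha\sigma_M|)$. Applying it to both members of an optimal pair shows that its push-forward has the same Lipschitz constant on $\Ps$. Together with Prop.~\ref{prop:main}, this shows that $A$ is $q$-Lipschitz. If $\alpha\le2/(\sigma_M+\rho)$, then
\[
-(1-\alpha\rho)\le1-\alpha\sigma_M\le1-\alpha\sigma_m\le1-\alpha\rho,
\]
so $q\le1$. This proves (i), and (ii) follows by induction from the triangle inequality.

For (iii), let $X$ have law $\mu^*$, and put $Y=X-\alpha\nabla f(X)$ and $\nu=\law Y$. Given $\eta\in\dom P$, glue a vector $X'$ with law $\eta$ so that $(X',Y)$ is optimal. Since $\sigma_M\le1/\alpha$,
\[
\|X'-Y\|^2-\|X-Y\|^2=\|X'-X\|^2+2\alpha\,\langle\nabla f(X),X'-X\rangle\ge2\alpha\,\bigl(\E f(X')-\E f(X)\bigr).
\]
Using $D(\eta)\ge D(\mu^*)$, we obtain
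\[
P(\eta)+\frac{W^2(\eta,\nu)}{2\alpha}\ge D(\eta)-\E f(X)+\frac{\|X-Y\|^2}{2\alpha}\ge P(\mu^*)+\frac{W^2(\mu^*,\nu)}{2\alpha}.
\]
Thus $A(\mu^*)=T_\alpha(\nu)=\mu^*$, and the rate follows from (i).
\end{proof}

\section{Examples}\label{sec:ex}

The first two examples show that \eqref{eqn:main} and \eqref{eqn:firm} can hold with equality. The third shows that convexity along ordinary geodesics is not enough.

\begin{example}
Let $P=-\frac\rho2M$. Then $P_\rho=0$ and $S_\alpha$ is the identity. So $T_\alpha(\mu)=(1-\alpha\rho)^{-1}\cdot\mu$, and \eqref{eqn:main} is an equality for all $\mu,\nu$.

The constant in Prop.~\ref{prop:cases}(ii) is also attained. Take $g(x)=\frac\lambda2|x|^2$. By Lemma~\ref{lem:scale}, $T_\alpha$ is the dilation by $(1+\alpha\lambda)^{-1}$ followed by a proximity operator of $\int\Theta(u)\,dx$. The latter commutes with translations, so equality holds whenever $\nu$ is a translate of $\mu$.
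\end{example}

\begin{example}
Let $P$ be the indicator function of the set of Dirac masses, which is convex. Then $T_\alpha(\mu)$ is the Dirac mass at the mean $m_\mu$ of $\mu$, and $W(\mu,T_\alpha(\mu))$ is the standard deviation $s_\mu$. Inequality \eqref{eqn:firm} reduces to the familiar bound
\[
|m_\mu-m_\nu|^2+(s_\mu-s_\nu)^2\le W^2(\mu,\nu).
\]
This is an equality when $\nu$ is obtained from $\mu$ by a dilation and a translation. Hence the coefficient of the second term in \eqref{eqn:firm} cannot be increased.
\end{example}

\begin{example}\label{ex:geo}
For $z\in\R^2$, let $\nu_z$ assign mass $1/2$ to each of $z$ and $-z$. Then $W(\nu_z,\nu_{z'})=\min(|z-z'|,|z+z'|)$. The set $\{\nu_{(1,t)}:|t|\le1/2\}$ is a geodesic segment, so its indicator function is convex along geodesics. For $0<|\varepsilon|<1$,
\[
W^2\bigl(\nu_{(\varepsilon,1)},\nu_{(1,t)}\bigr)=\min\bigl((1-\varepsilon)^2+(1-t)^2,\;(1+\varepsilon)^2+(1+t)^2\bigr).
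\]
The projection of $\nu_{(\varepsilon,1)}$ onto the segment is therefore $\nu_{(1,1/2)}$ if $\varepsilon>0$, and $\nu_{(1,-1/2)}$ if $\varepsilon<0$. So $\nu_{(\varepsilon,1)}$ and $\nu_{(-\varepsilon,1)}$, which are at distance $2|\varepsilon|$, have projections at distance one. No Lipschitz or H\"older estimate is possible.
\end{example}

\section{Conclusion}\label{sec:conc}

The Wasserstein proximity operator of a penalty that is weakly convex along generalized geodesics has the same Lipschitz constant as its Euclidean counterpart. In particular, the JKO step of a convex energy and the projection under a density constraint are non-expansive. The proof replaces the comparison of two bases by the comparison of two penalties, one of which is a weakly convex tilt of the other.

Some questions remain. For $1/\sigma_M<\alpha\le2/(\sigma_M+\rho)$, the ISTA operator in \eqref{eqn:ISTA} is non-expansive, but we have not identified its fixed points. The difficulty is that $I-\alpha\nabla f$ need not be an optimal map in this range. It would also be of interest to know on which Riemannian manifolds the JKO step of the entropy is non-expansive, since Lemma~\ref{lem:tilt} uses the linear structure of $\R^n$.

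\end{document}
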